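\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Res}{\mathcal R}
\newcommand{\cell}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\un}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{\textbf{Exponentially fast invasion of unstable periodic flows in the two-dimensional Navier--Stokes equations}}
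\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A localised disturbance of an unstable state is usually expected to spread at a finite speed. We prove that this fails for the incompressible Navier--Stokes equations in the plane, and we find the correct law. Take a steady, spatially periodic flow, unstable with growth rate $\lambda$ under perturbations of the same period. For a generic such flow and a generic compactly supported perturbation, the disturbed region has radius of order exactly $e^{\lambda t/3}$. We also identify the solution in the front: it lies on the unstable manifold of the periodic problem, at a position given by a homogeneous function of degree $-3$. The perturbation need not be small, and no assumption is made on the modes with other periods, which may grow faster.
\end{abstract}

\section{Introduction}
\subsection{The model and the question}
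Let $\Gamma=\Z\gamma_1+\Z\gamma_2$ be a lattice of $\R^2$, with cell $\cell=[0,1)\gamma_1+[0,1)\gamma_2$ and torus $\T=\R^2/\Gamma$. Let $\V$ be the space of smooth, $\Gamma$-periodic, divergence-free vector fields. Every $U\in\V$ is a steady solution of
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+f,\qquad \dv u=0\qquad(t>0,\ x\in\R^2)
\end{equation}
for the periodic force $f=\PP(U\cdot\nabla U)-\Delta U$, where $\PP$ is the Leray projector. Taking the viscosity equal to $1$ is no restriction, since $U$ may be large. We start \eqref{NS} from $U+v_0$, with $v_0$ in the space $\D$ of smooth, compactly supported, divergence-free fields. The disturbance $v=u-U$ solves
\begin{equation}\label{eqv}
\partial_tv=\Delta v-\PP\dv\sigma(v),\qquad \sigma(v)=\sigma_1(v)+v\otimes v,\qquad\sigma_1(v)=U\otimes v+v\otimes U.
\end{equation}
By the usual energy estimates, \eqref{eqv} has a unique global solution that is continuous in time with values in every $H^j(\R^2)$. Set
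$$
r_\e(t)=\sup\{|x|:\ |v(t,x)|\geq\e\}\qquad(\sup\emptyset=0).
$$
We ask how fast $r_\e(t)$ grows when $U$ is unstable and, first of all, whether $r_\e(t)=O(t)$.

\subsection{Motivation and known results}
The theory of absolute and convective instabilities \cite{HM} and the marginal stability conjecture \cite{DL,vS} assign to an unstable state a finite spreading speed. For parabolic equations without a comparison principle, a rigorous selection theorem is due to Avery and Scheel \cite{AS}. The review \cite{AHS} describes the present state of the subject, and lists the invasion of periodic patterns among the open problems (Section 7.3 there). In fluids, this is the problem of secondary instability. Brancher and Chomaz \cite{BC} studied it numerically, at the linear level, for a single row of vortices.

The obstacle specific to \eqref{NS} is the pressure, which acts at a distance. When $U=0$, a compactly supported velocity generically acquires a tail of size $|x|^{-3}$ at once. This goes back to Dobrokhotov and Shafarevich \cite{DS}, and Brandolese and Vigneron \cite{BV} computed the tail: it is a potential flow determined by $\int_0^t\!\int v\otimes v$. For Euler flows without decay, Cozzi and Kelliher \cite{CK} bound from above the effect of a distant change in the data. Nonlinear instability theorems such as \cite{FPS} follow a disturbance until it first reaches a fixed size. None of these works locates the level sets for large times. To our knowledge, it has remained open whether an unstable doubly periodic flow is invaded at finite speed.

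For scalar Fisher--KPP equations, algebraic tails are known to accelerate fronts. With diffusion $(-\Delta)^s$ in $\R^d$ and growth rate $\lambda$, the level sets move like $e^{\lambda t/(d+2s)}$, see Cabr\'e--Roquejoffre \cite{CR} and Cabr\'e--Coulon--Roquejoffre \cite{CCR}. The technique of locating such a front by freezing a far away point, and timing a reduced problem with small data, is used by Hamel and Roques \cite{HR} and by Chalmin and Roquejoffre \cite{ChR}. All these proofs rest on positivity and on the comparison principle, and \eqref{eqv} has neither.

\subsection{Results and plan of the paper}
Let $Lw=\Delta w-\PP\dv\sigma_1(w)$ act on the divergence-free fields of $L^2(\T)$, \emph{constants included}. It has compact resolvent and generates an analytic semigroup. Let $\lambda=\lambda(U)$ be the largest real part of its eigenvalues. We have $\lambda\geq0$, because the mean of $w$ is conserved. Let $\Pi$ be the spectral projection on the eigenvalues of real part $\lambda$, and $\E$ the space of real fields in its range. We will use the following condition, which says that a uniform wind excites the instability.

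\medskip
\noindent{\bf (H)} \emph{We have $\lambda>0$, the eigenvalues of real part $\lambda$ are semisimple, and $\Pi\be\neq0$ for some constant vector $\be\in\R^2$.}

\begin{thm}\label{t1}
{\rm(i)} Assume {\rm(H)}. There are $\e_0>0$ and an open dense set $\D^*\subset\D$ such that, for $v_0\in\D^*$ and $0<\e\leq\e_0$, there is $C>0$ for which
\begin{equation}\label{main}
C^{-1}e^{\lambda t/3}\leq r_\e(t)\leq Ce^{\lambda t/3}\quad\hbox{for all large $t$.}
\end{equation}
Moreover $t^{-1}\ln\|v(t)\|_{L^2(\R^2)}\to\lambda/3$ as $t\to+\infty$.

{\rm(ii)} If $\lambda=0$, then $r_\e(t)=O(e^{\delta t})$ for all $v_0\in\D$, $\e>0$ and $\delta>0$.
\end{thm}
Here, open means open for the $C^1$ norm among the data supported in any given ball. Dense means dense for the uniform convergence on $\R^2$ of all derivatives. Condition (H) is the typical situation:
\begin{thm}\label{t2}
For every lattice, {\rm(H)} holds on a $C^\infty$ open and dense subset of $\{U\in\V:\lambda(U)>0\}$. It holds in particular for
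\begin{equation}\label{ex}
U(x)=\big(1+\beta\sin x_2,\ \eta\sin(2x_1/3)\big),\qquad\Gamma=3\pi\Z\times2\pi\Z,
\end{equation}
if $\beta$ is large and $\eta\neq0$ is small enough, depending on $\beta$.
\end{thm}

Theorem \ref{t1} will follow from a description of the whole front, which needs no genericity. Let $k+1$ be the size of the largest Jordan block of $L$ on the range of $\Pi$, and set
\begin{equation}\label{m}
m(t)=(1+t)^ke^{\lambda t},\qquad R(t)=m(t)^{1/3},\qquad\hbox{so that}\quad\|e^{tL}\|_{L^2\to L^2}\leq Cm(t).
\end{equation}
When $\lambda>0$, each $\phi\in\E$ gives rise to a periodic solution of \eqref{eqv} that behaves like $e^{tL}\phi$ as $t\to-\infty$ (Lemma \ref{lW}). We call $W(\phi)$ its value at $t=0$.
\begin{thm}\label{t3}
Assume $\lambda>0$, and let $v_0\in\D$. There are $A_1,A_2\in\E$ such that the function $A(x)=r^{-3}(A_1\cos3\theta+A_2\sin3\theta)$, $x=(r\cos\theta,r\sin\theta)$, satisfies for every $\eta>0$
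\begin{equation}\label{prof}
\lim_{t\to+\infty}\ \sup_{|x|\geq\eta R(t)}\Big|v(t,x)-W\big(e^{tL}A(x)\big)(x)\Big|=0.
\end{equation}
\end{thm}
The function $A$ is given by \eqref{A} below, and $\D^*$ is the set of data for which $A\not\equiv0$. When $\E$ is one-dimensional, the level curves of the amplitude are the six-petalled curves $r^3=c\,e^{\lambda t}|\cos(3\theta-\theta_0)|$.

Section \ref{s2} describes the mechanism. Section \ref{s3} treats the periodic problem, and Section \ref{s4} reduces the dynamics far from the origin to that problem. Theorems \ref{t1} and \ref{t3} are proved in Section \ref{s5}, and Theorem \ref{t2} in Section \ref{s6}.

\section{The mechanism behind Theorem \ref{t1}, discussion}\label{s2}
This section is informal and is not used in the proofs. Seen from a point at a large distance $\rho$, the disturbed region acts through its total stress $Q(t)=\int\sigma(v)\,dx$. It creates a pressure gradient of size $|Q(t)|\rho^{-3}$, almost constant over many cells. By (H), the resulting wind seeds the unstable periodic mode, which is of order one when $e^{\lambda t}\approx\rho^3$. The disturbed region then has area $e^{2\lambda t/3}$, so that $e^{-\lambda t}Q(t)$ is integrable. Hence only the early history contributes to the seed, and we do not need to understand the possibly chaotic wake.

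The main difficulty is that perturbations with other periods may grow at a rate $\Lambda$ much larger than $\lambda$. Over a time of order $\ln\rho$, they may amplify errors by a large power of $\rho$. We must show that they are hardly seeded, and we do it with finite differences along the lattice. Each difference gains a fixed power of $\rho$ in the seed, while differences of all orders grow at most at one and the same rate. So a difference of high order stays very small. By interpolation the first difference is small too, which means that the solution is locally almost periodic. Beating a crude growth rate by accuracy of high order is also the principle of Grenier's instability method \cite{G}.

Several questions are not settled here. We do not describe the region $|x|=o(R(t))$, and when $\lambda=0$ we do not prove that the speed is finite. Parallel shear flows never satisfy (H). Dimension two is used, above all, in the a priori bound of Lemma \ref{lap}.

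\section{The transients in one cell}\label{s3}
In Sections \ref{s3} to \ref{s5} we assume $\lambda>0$; the case $\lambda=0$ is dealt with at the end of Section \ref{s51}. We write $\|\cdot\|$ for the supremum norm in $x$, and $\jp x=(1+|x|^2)^{1/2}$.

Let $G_t$ be the heat kernel and $\Phi=-(2\pi)^{-1}\ln|x|$. On symmetric matrix fields, $-e^{t\Delta}\PP\dv$ is the convolution with the kernel
$$
F(t,x)S=-S\nabla G_t(x)-\nabla\big(S:\nabla^2(G_t*\Phi)\big)(x).
$$
Set $F_\infty(x)S=-\nabla(S:\nabla^2\Phi)(x)$. From $\nabla(G_t*\Phi)=(1-e^{-|x|^2/4t})\nabla\Phi$ we get the classical bounds (see \cite{BV})
\begin{equation}\label{F}
|\nabla^jF(t,x)|\leq C_j(\sqrt t+|x|)^{-3-j},\qquad|F(t,x)-F_\infty(x)|\leq Ct|x|^{-5}.
\end{equation}
In particular $\|F(t)\|_{L^1}\leq Ct^{-1/2}$. Identifying $\R^2$ with $\mathbb C$, we have
\begin{equation}\label{Finf}
F_\infty(x)S=\frac1\pi\,\overline{S^\circ x^{-3}},\qquad S^\circ:=S_{11}-S_{22}+2iS_{12}.
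\end{equation}
With $(F\star g)(t)=\int_0^tF(t-s)*g(s)\,ds$, equation \eqref{eqv} reads $v=e^{t\Delta}v_0+F\star\sigma(v)$. The same formula holds for periodic solutions.

We will often use the following fact. If $y\geq0$ is bounded on $[0,T]$ and $\beta\geq4\pi P^2$, then
\begin{equation}\label{Gr}
y(t)\leq be^{\beta t}+P\int_0^t\frac{y(s)\,ds}{\sqrt{t-s}}\ \hbox{ on $[0,T]$}\quad\Longrightarrow\quad y(t)\leq2be^{\beta t}\ \hbox{ on $[0,T]$}.
\end{equation}
To see it, estimate $\sup e^{-\beta t}y(t)$ using $\int_0^\infty s^{-1/2}e^{-\beta s}ds=\sqrt{\pi/\beta}$.

\begin{lm}\label{lcell}
Let $w$ and $g$ be bounded, measurable and $\Gamma$-periodic on $[0,T]\times\R^2$, not necessarily divergence-free, with $w=g+F\star\sigma_1(w)$. Then $\|w(t)\|\leq C\,\mathcal S[\|g\|](t)$, where
$$
\mathcal S[y](t)=y(t)+\int_0^t\big(1+(t-s)^{-1/2}\big)m(t-s)y(s)\,ds.
$$
\end{lm}
\proof The field $w-g$ is divergence-free. It is the mild solution of $\partial_tz=Lz-\PP\dv\sigma_1(g)$, $z(0)=0$. So it suffices to show that, for periodic $S$,
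\begin{equation}\label{sg}
\|e^{tL}\PP\dv S\|\leq C(1+t^{-1/2})m(t)\|S\|.
\end{equation}
The field $z=e^{tL}\PP\dv S$ solves $z=-F(t)*S+F\star\sigma_1(z)$, and iteration gives \eqref{sg} for $t\leq2$. For $t\geq2$, write $e^{tL}=e^Le^{(t-2)L}e^L$, and use \eqref{m} and the boundedness of $e^L$ from $L^2(\T)$ to $L^\infty(\T)$. \fin

Since $m(s)\leq e^{-\lambda(t-s)}m(t)$ for $s\leq t$, we have, for $\kappa<\lambda$,
\begin{equation}\label{S}
\mathcal S[e^{\kappa\,\cdot}]\leq Cm,\qquad\mathcal S[m]\leq C(1+t)^{k+1}m,\qquad\mathcal S[m^2]\leq Cm^2.
\end{equation}
The next lemma is the standard construction of the strong unstable manifold.

\begin{lm}\label{lW}
For $\phi\in\E$ there is a unique periodic solution $w_\phi$ of \eqref{eqv}, defined for all times, such that $\|w_\phi(s)-e^{sL}\phi\|=O(e^{3\lambda s/2})$ as $s\to-\infty$. The map $W:\phi\mapsto w_\phi(0)$ is continuous from $\E$ to $C(\T)$, and $W(\phi)=\phi+O(\|\phi\|^2)$ as $\phi\to0$.
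\end{lm}
\proof Write Duhamel's formula from a time $s_0$ and let $s_0\to-\infty$. This shows that such a solution satisfies
$$
w(s)=e^{sL}\phi-\int_{-\infty}^se^{(s-s')L}\PP\dv(w\otimes w)(s')\,ds'.
$$
For $s\leq0$ we have $\|e^{sL}\phi\|\leq C\|\phi\|e^{3\lambda s/4}$. By \eqref{sg}, the symmetric bilinear map defined by the integral sends two fields bounded by $c_1e^{3\lambda s/4}$ and $c_2e^{3\lambda s/4}$ to a field bounded by $Cc_1c_2e^{3\lambda s/2}$. So the contraction principle applies for the norm $\sup_{s\leq s_*}e^{-3\lambda s/4}\|w(s)\|$. The time $s_*$ is locally uniform in $\phi$, and $s_*=0$ for small $\phi$. We conclude by the global well-posedness of the Navier--Stokes equations on $\T$. \fin

\section{Communications between distant cells}\label{s4}
Let $D_ig(x)=g(x+\gamma_i)-g(x)$ for $i=1,2$, and $|D^jg|=\max_{j_1+j_2=j}|D_1^{j_1}D_2^{j_2}g|$. The $D_i$ commute with convolutions \emph{and with the multiplication by $U$}.

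Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ for $|x|\leq1/2$ and to $0$ for $|x|\geq1$. For $\ell\geq1$ we split $F=F_\ell+F^\ell$, with $F_\ell(t,x)=\chi(x/\ell)F(t,x)$. By \eqref{F},
\begin{equation}\label{far}
|D^jF^\ell(t,x)|\leq C_j(\ell+|x|)^{-3-j},\qquad\|D^jF^\ell(t)\|_{L^1}\leq C_j\ell^{-1-j}.
\end{equation}
Choose $c_U$ such that $(2\|U\|+1)\|F(t)\|_{L^1}\leq c_Ut^{-1/2}$. We fix
\begin{equation}\label{const}
\kappa=\tfrac{11}{12}\lambda,\quad\lambda'=\tfrac{13}{12}\lambda,\quad\Lambda=\max(\lambda,4\pi c_U^2),\quad\hbox{and an integer }N\geq12\Lambda/\lambda.
\end{equation}
Set $[g]_n=\max_{j\leq n}\|\jp x^{3+j}D^jg\|$. For the density statement in Theorem \ref{t1} we need a larger class of data. Let $\D_M$ be the set of divergence-free $v_0\in\bigcap_jH^j(\R^2)$ with $[v_0]_N+\|\nabla v_0\|\leq M$. Unless otherwise stated, constants depend only on $\Gamma$, $U$ and $M$.

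\subsection{Three lemmas}
\begin{lm}\label{lap}
Let $v_0\in\D_M$. Then
\begin{equation}\label{poly}
\|v(t)\|\leq C(1+t)^3,\qquad[e^{t\Delta}v_0]_N\leq C(1+\sqrt t).
\end{equation}
Moreover $\sup_{t\leq T}[v(t)]_0\leq C(T)$ for all $T$, and $[v(t)]_N$ is finite for small $t$.
\end{lm}
\proof Polynomial bounds of this kind are due to Zelik \cite{Z}; we recall the local energy argument. Work on $[0,T]$ with $T\geq1$. The maximum principle gives $\|{\rm curl}\,u\|\leq CT$. For $r\geq1$ let
$$
y(t)=\sup_{z\in\R^2}r^{-2}\int\chi\Big(\frac{x-z}r\Big)|u(t,x)|^2dx.
$$
The interior estimate for the div-curl system in balls of radius $\sqrt r$ gives $\|u\|\leq C\sqrt r(\sqrt y+T)$. The pressure is $(-\Delta)^{-1}\dv\dv(u\otimes u)$. Apply the Calder\'on--Zygmund inequality to the part of $u\otimes u$ in $B(z,2r)$, and the bound $|\nabla^3\Phi|\leq C|x|^{-3}$ to the rest. This gives $\|p-c\|_{L^2(B(z,r))}\leq Cr\|u\|\sqrt y$ for some $c=c(t,z)$. The local energy identity then yields
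$$
y(t)\leq C+C\int_0^t\Big(r^{-1/2}(\sqrt y+T)y+\sqrt y\Big)ds.
$$
As long as $\sqrt y+T\leq\sqrt r/T$, the integrand is at most $2y/T+T$. Hence $y\leq C_1T^2$, with $C_1$ independent of $r$ and $T$. If $\sqrt r=(\sqrt{C_1}+2)T^2$, this persists up to time $T$, and $\|u\|\leq CT^3$.

Next, we claim that for every $n$
\begin{equation}\label{conv}
[F(t)*g]_n\leq C_n(1+t^{-1/2})[g]_n.
\end{equation}
At a point with $|x|\leq2$ the required bound is clear. If $|x|\geq2$, split $F$ with $\ell=|x|/2$. Put the differences on $g$ in $F_\ell*g$, and on the kernel in $F^\ell*g$. Then use \eqref{far} and $\|g\|_{L^1}\leq C[g]_0$. The kernel $t^{-1/2}G_t$ also satisfies the first bound in \eqref{F}, which gives the second part of \eqref{poly}.

Finally, $v$ solves a linear Volterra equation whose coefficients are bounded by \eqref{poly}. By \eqref{conv}, its Picard series converges for $[\cdot]_0$, and this bounds $[v(t)]_0$. By \eqref{conv} and the Leibniz rule, the nonlinear equation is solved by contraction for $[\cdot]_N$ on a short time interval. \fin

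The truncated kernel transmits almost nothing over distances much larger than $\ell$.
\begin{lm}\label{lrange}
Let $P,\ell\geq1$ and $Z\subset\R^2$. Let $d\geq0$ be bounded on $[0,T]\times\R^2$, with $d\leq P\un_Z+P|F_\ell|\star d$. Then
$$
d(t,x)\leq2P\exp\big(CP^2t-\dist(x,Z)/\ell\big).
$$
\end{lm}
\proof Fix $x$, and let $y(t)=\sup_{x'}e^{-|x'-x|/\ell}d(t,x')$. As $F_\ell(t)$ is supported in the ball of radius $\ell$, we have $y(t)\leq Pe^{-\dist(x,Z)/\ell}+CP\int_0^t(t-s)^{-1/2}y(s)ds$. Apply \eqref{Gr}. \fin

We also need the discrete form of the Landau--Kolmogorov inequalities.
\begin{lm}\label{lint}
For bounded $g$ and $0\leq j\leq N$,
$$
\|D^jg\|\leq C_N\|g\|^{1-j/N}\|D^Ng\|^{j/N},\qquad\|D^N(g\otimes g)\|\leq C_N\|g\|\,\|D^Ng\|.
$$
\end{lm}
\proof Writing $g(x+n\gamma_i)-g(x)$ as a sum of $n$ differences, we get $\|D_ig\|\leq\frac2n\|g\|+\frac{n-1}2\|D_i^2g\|$ for all integers $n\geq1$. Hence $\|D_ig\|^2\leq4\|g\|\|D_i^2g\|$. Applied to the differences of $g$, this shows that $j\mapsto2^{j^2}\|D^jg\|$ is log-convex, which gives the first inequality. The second follows by the Leibniz rule. \fin

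\subsection{Reduction to one cell}
The next statement is the core of the paper. It turns a rough bound on the whole plane into a sharp one far away. Recall that $Q(t)=\int_{\R^2}\sigma(v(t))\,dx$.
\begin{prop}\label{p}
There are $\delta\in(0,1)$, $\rho_0$ and $C$ with the following property. Let $v_0\in\D_M$, $K\geq1$ and $T>0$ be such that
\begin{equation}\label{rough}
|v(t,x)|\leq Ke^{\lambda't}\jp x^{-3}\quad\hbox{on }[0,T]\times\R^2.
\end{equation}
Let $|x_0|=\rho\geq\rho_0$, set $a(t)=Km(t)\rho^{-3}$, and assume $a(T)\leq\delta$. Then, for $t\leq T$,
\begin{equation}\label{p1}
|v(t,x)|\leq Ca(t),\qquad|Dv(t,x)|\leq C\rho^{-1/4}a(t)\qquad\hbox{if }|x-x_0|\leq\rho/10.
\end{equation}
If $v_0\in\D$ we also have, with $C$ and $\rho_0$ depending on $v_0$,
\begin{equation}\label{p2}
|v(t,x)-z(t,x)|\leq Ca(t)\big(a(t)+\rho^{-1/6}\big)\qquad\hbox{if }x\in x_0+\cell,
\end{equation}
where $z(t)=\int_0^te^{(t-s)L}\big(F_\infty(x_0)Q(s)\big)ds$, the vector $F_\infty(x_0)Q(s)$ being seen as a constant field.
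\end{prop}
\proof The condition $a(T)\leq\delta$ implies $e^{\lambda T}\leq\rho^3$, so $T\leq C\ln\rho$. We take $\ell=\sqrt\rho$ and write
$$
v=h+F_\ell\star\sigma(v),\qquad h=e^{t\Delta}v_0+F^\ell\star\sigma(v).
$$

\noindent{\bf 1. The long range part is small and varies slowly.} By \eqref{poly} and \eqref{rough},
$$
|\sigma(v)(s,y)|\leq C(1+s)^6\min\big(1,Ke^{\lambda's}\jp y^{-3}\big).
$$
For $b\geq1$ we have $\int\jp y^{1/2}\min(1,b\jp y^{-3})dy\leq Cb^{5/6}$. As $5\lambda'/6<\kappa$ and $e^{(\lambda'-\lambda)T}\leq\rho^{1/4}$, we obtain
\begin{equation}\label{sig}
\int\jp y^{1/2}|\sigma(v)(s,y)|dy\leq CKe^{\kappa s},\qquad\frac1\ell\sup_{|y|\geq\rho/8}|\sigma(v)(s,y)|\leq CK\rho^{-3-1/5}e^{\lambda s}.
\end{equation}
Let $|x|\geq\rho/4$. In the convolution $F^\ell\star\sigma(v)$, use the first bounds of \eqref{far} and \eqref{sig} where $|y|\leq\rho/8$, and the second ones elsewhere. Together with \eqref{poly}, this gives for $j\leq N$
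\begin{equation}\label{h}
|D^jh(t,x)|\leq C\ell^{-j}K\rho^{-3}\big(e^{\kappa t}+\rho^{-1/5}e^{\lambda t}\big).
\end{equation}
By the Leibniz rule, $\tilde h=\chi(2(x-x_0)/\rho)h$ satisfies \eqref{h} on the whole plane.

Let $w$ be the bounded continuous solution of
\begin{equation}\label{w}
w=\tilde h+F_\ell\star\sigma(w).
\end{equation}
It exists for short times, and can be continued as long as it stays bounded. We shall prove by continuity that
\begin{equation}\label{boot}
\|w(t)\|\leq C_0a(t)
\end{equation}
on $[0,T]$, for a suitable $C_0\geq1$. In Steps 2 and 3 we assume \eqref{boot} on some $[0,T']$, and also $C_NC_0\delta\leq1$. The constants $C$ there do not depend on $C_0$ or $\delta$.

\medskip\noindent{\bf 2. The field $w$ is almost periodic.} Take $N$ differences in \eqref{w}. Lemma \ref{lint} gives $\|D^N\sigma(w)\|\leq(2\|U\|+1)\|D^Nw\|$, so that
$$
\|D^Nw(t)\|\leq C\rho^{-N/2}K\rho^{-3}e^{\Lambda t}+c_U\int_0^t\frac{\|D^Nw(s)\|}{\sqrt{t-s}}ds.
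$$
By \eqref{const} we have $e^{\Lambda T}\leq\rho^{N/4}$. So \eqref{Gr} yields $\|D^Nw(t)\|\leq C\rho^{-N/4}a(t)$. Interpolating with \eqref{boot},
\begin{equation}\label{Dw}
\|Dw(t)\|\leq CC_0\rho^{-1/4}a(t).
\end{equation}

\noindent{\bf 3. In each cell, $w$ grows at the periodic rate.} Fix any $x_1\in\R^2$. Let $w_1(t)$ be the periodic field equal to $w(t)$ on $x_1+\cell$. Summing differences along a lattice path, we get
$$
|w(t,y)-w_1(t,y)|\leq C\jp{y-x_1}\|Dw(t)\|.
$$
Define the periodic field $g$ by $w_1=g+F\star\sigma_1(w_1)$. On $x_1+\cell$, equation \eqref{w} gives
$$
g=\tilde h-F^\ell\star\sigma_1(w_1)+F_\ell\star\sigma_1(w-w_1)+F_\ell\star(w\otimes w).
$$
We have $\int\jp y|F_\ell(t,y)|dy\leq C(t^{-1/2}+\ln\rho)$. Hence, by \eqref{far}, \eqref{boot} and \eqref{Dw},
\begin{equation}\label{g}
|g-\tilde h|\leq Ca(t)\big(C_0\rho^{-1/5}+C_0^2a(t)\big)\quad\hbox{on }x_1+\cell.
\end{equation}
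Apply Lemma \ref{lcell}, with \eqref{S}, \eqref{h}, \eqref{g} and $T\leq C\ln\rho$. Since $x_1$ is arbitrary,
$$
\|w(t)\|\leq C_1a(t)\big(1+C_0\rho^{-1/6}+C_0^2\delta\big).
$$
Here $C_1\geq1$ is independent of $C_0$, and we may assume $\|w(0)\|\leq C_1a(0)$. Choose $C_0=4C_1$, then $\delta\leq C_0^{-2}$ and $\rho_0\geq C_0^6$. The right-hand side is then at most $\frac34C_0a(t)$. So \eqref{boot}, \eqref{Dw} and \eqref{g} hold on $[0,T]$.

\medskip\noindent{\bf 4. Return to $v$.} With $P=C(\ln\rho)^7$, the bound \eqref{poly} gives $|h|\leq P$ and $|\sigma(v)-\sigma(w)|\leq P|v-w|$. Moreover $h=\tilde h$ on $B(x_0,\rho/4)$. By Lemma \ref{lrange}, on $[0,T]\times B(x_0,\rho/8)$ we have
\begin{equation}\label{vw}
|v-w|\leq2P\exp\big(CP^2T-\sqrt\rho/8\big)\leq\rho^{-4}\leq\rho^{-1}a(t),
\end{equation}
if $\rho_0$ is large. This proves \eqref{p1}.

\medskip\noindent{\bf 5. Identification of the seed.} Let $v_0\in\D$ and $x\in x_0+\cell$. Then $|e^{t\Delta}v_0(x)|\leq Ce^{-c\rho^2/T}\leq C\rho^{-4}$. For $|y|\leq\rho/8$ and $t\leq T$, \eqref{F} gives
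$$
|F^\ell(t,x-y)-F_\infty(x_0)|\leq C(T\rho^{-5}+\jp y\rho^{-4})\leq C\rho^{-7/2}\jp y^{1/2}.
$$
Set $g_0(t)=\int_0^tF_\infty(x_0)Q(s)ds$. The first bound in \eqref{sig} controls the error just written, as well as the part of $Q$ coming from $|y|\geq\rho/8$. The second bound controls the rest of $h$. Thus
$$
|h(t,x)-g_0(t)|\leq C\rho^{-1/5}a(t).
$$
On the other hand $z=g_0+F\star\sigma_1(z)$. Take $x_1=x_0$ in Step 3 and apply Lemma \ref{lcell} to $w_1-z$. With \eqref{g} and \eqref{S}, we find $\|w_1(t)-z(t)\|\leq Ca(t)(a(t)+\rho^{-1/6})$. Then \eqref{vw} gives \eqref{p2}. \fin

\section{The front in the full model}\label{s5}
\subsection{The upper bound}\label{s51}
\begin{lm}\label{lK}
There is $K\geq1$ such that \eqref{rough} holds for all $v_0\in\D_M$ and all $T$.
\end{lm}
\proof Let $K(T)=\max(1,\sup_{t\leq T}e^{-\lambda't}[v(t)]_0)$, which is finite by Lemma \ref{lap}. Take $T$ so large that $m(T)\geq\rho_0^3$, and let $x\in\R^2$. If $K(T)m(T)\leq\delta|x|^3$, then \eqref{p1} applies at $x_0=x$. Otherwise $\jp x^3\leq CK(T)m(T)$, and we use \eqref{poly}. In both cases
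$$
\jp x^3|v(T,x)|\leq C(1+T)^3m(T)K(T).
$$
This is at most $\frac12K(T)e^{\lambda'T}$ for $T\geq T_0$, where $T_0$ is uniform on $\D_M$. As $K(\cdot)$ is nondecreasing, we get $K(T)\leq\max(K(T_0),K(T)/2)$. So $K(T)\leq K(T_0)$, which Lemma \ref{lap} bounds uniformly on $\D_M$. \fin

Proposition \ref{p} now applies at all times with a fixed $K$. From \eqref{p1} and \eqref{sig},
\begin{equation}\label{up}
|v(t,x)|\leq C\frac{m(t)}{|x|^3}\ \hbox{ for }|x|\geq CR(t),\qquad|Q(t)|\leq Ce^{\kappa t}.
\end{equation}
With \eqref{poly}, this yields
\begin{equation}\label{up2}
r_\e(t)\leq C_\e R(t),\qquad\|v(t)\|_{L^2}\leq C(1+t)^3R(t).
\end{equation}
The proof of \eqref{up2} used only the positivity of $\lambda$ and the inequality in \eqref{m}. If $\lambda(U)=0$, it therefore applies with $k=0$ and any positive number in place of $\lambda$. This proves Theorem \ref{t1} (ii).

\subsection{Proof of Theorem \ref{t3}}
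For $v_0\in\D_M$ and $x\neq0$, define
\begin{equation}\label{A}
A(x)=A[v_0](x)=\int_0^{+\infty}e^{-sL}\Pi\big(F_\infty(x)Q(s)\big)ds\ \in\E.
\end{equation}
The integral converges by \eqref{up}, since $e^{-sL}\Pi=O((1+s)^ke^{-\lambda s})$. By \eqref{Finf}, $A$ has the form stated in the theorem. Split the field $z$ of Proposition \ref{p} by $\Pi$ and $1-\Pi$. The rest of the spectrum has real part bounded away from $\lambda$, so there is $\lambda_1<\lambda$ such that
\begin{equation}\label{zA}
\|z(t)-e^{tL}A(x_0)\|\leq C\rho^{-3}e^{\lambda_1t}.
\end{equation}

Let $v_0\in\D$, $t_n\to+\infty$ and $\rho_n=|x_n|\geq\eta R(t_n)$. The sequence $\phi_n=e^{t_nL}A(x_n)$ is bounded in $\E$, and we may assume $\phi_n\to\phi$. Write $x_n=\xi_n+y_n$ with $\xi_n\in\Gamma$, $y_n\in\cell$, and assume that $y_n$ converges. The fields
$$
v_n(s,y)=v(t_n+s,\xi_n+y)
$$
solve \eqref{eqv}. As $W$ is continuous, it is enough to prove that $v_n(0)\to w_\phi(0)$ uniformly on $\cell$ along a subsequence. Note that every power of $t_n$ is negligible with respect to every positive power of $\rho_n$.

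\medskip\noindent{\bf 1. Small amplitudes.} For $-t_n\leq s\leq0$ we have $Km(t_n+s)\rho_n^{-3}\leq K\eta^{-3}e^{\lambda s}$. Fix $\tau>0$ with $K\eta^{-3}e^{-\lambda\tau}\leq\delta$. By \eqref{p1},
\begin{equation}\label{vn}
|v_n|\leq Ce^{\lambda s},\quad|Dv_n|\leq C\rho_n^{-1/4}\qquad(-t_n\leq s\leq-\tau,\ |y|\leq\rho_n/20).
\end{equation}
Write the integral equation for $v_n$ from any fixed time $s_0<-\tau$. By \eqref{F} and \eqref{poly}, the region $|y|\geq\rho_n/20$ contributes $O(t_n^6/\rho_n)$ on compact sets. The remaining terms are heat and $F$ potentials of uniformly bounded functions, so they are equicontinuous for $s>s_0$.

Hence a subsequence of $v_n$ converges, locally uniformly on $(-\infty,-\tau]\times\R^2$, to a bounded mild solution $w$ of \eqref{eqv}. It is periodic by \eqref{vn}. By \eqref{p2} and \eqref{zA}, it satisfies $\|w(s)-e^{sL}\phi\|\leq Ce^{2\lambda s}$. So $w=w_\phi$ by Lemma \ref{lW}. Using the bound on $Dv_n$ once more,
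\begin{equation}\label{ball}
\sup\big\{|v_n(-\tau,y)-w_\phi(-\tau,y)|:\ |y|\leq\rho_n^{1/5}\big\}\to0.
\end{equation}

\noindent{\bf 2. The last $\tau$ units of time.} On $[-\tau,0]$ set $d=|v_n-w_\phi|$. Take $\ell=\rho_n^{1/10}$, $P=Ct_n^7$ and $Z=\{|y|\geq\rho_n^{1/5}/2\}$, and let the time convolutions start at $-\tau$. By \eqref{ball}, \eqref{far} and \eqref{poly}, there are positive numbers $\e_n\to0$ such that
$$
d\leq\e_n+P\un_Z+|F_\ell|\star(C_2d+d^2),\qquad d\leq P,
$$
with $C_2$ independent of $n$. For a large $\beta$, independent of $n$, the function $b(s)=2\e_ne^{\beta(s+\tau)}$ satisfies $\e_n+(C_2+1)|F_\ell|\star b\leq b$. For large $n$ we have $b\leq1$, hence
$$
C_2d+d^2\leq(C_2+1)b+2P(d-b)_+.
$$
So $(d-b)_+\leq P\un_Z+2P|F_\ell|\star(d-b)_+$. Lemma \ref{lrange} gives, on $\cell$,
$$
d(0,\cdot)\leq b(0)+4P\exp\big(CP^2\tau-\rho_n^{1/10}/4\big)\to0.
$$
This proves Theorem \ref{t3}. \fin

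\subsection{The lower bound}
\begin{lm}\label{lgen}
Under {\rm(H)}, the set $\D^*=\{v_0\in\D:A[v_0]\not\equiv0\}$ is open and dense.
\end{lm}
\proof Suppose that data in $\D_M$ converge uniformly to an element of $\D_M$. By \eqref{poly} and \eqref{Gr}, the solutions converge uniformly on bounded time intervals. By Lemma \ref{lK}, \eqref{up} and dominated convergence, so do $Q(s)$ and $A(x)$ for each $s$ and $x$. Thus $A$ is continuous on $\D_M$ for the supremum norm, and $\D^*$ is open.

For the density, let $v_0\in\D$. Choose $g\in\D$ with $(\int g\otimes g)^\circ\neq0$. Then $(\int\sigma(v_0+\e g))^\circ$ is a nonzero polynomial in $\e$, so we may assume $Q(0)^\circ\neq0$. By \eqref{Finf}, $F_\infty(x)Q(0)$ then takes every nonzero value as $x$ varies. By (H), there is $x$ with $\Pi(F_\infty(x)Q(0))\neq0$. For small $\tau>0$, Lemma \ref{lap} shows that $v(\tau)$ lies in some $\D_M$, and \eqref{A} gives
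$$
A[v_0](x)-e^{-\tau L}A[v(\tau)](x)=\tau\,\Pi\big(F_\infty(x)Q(0)\big)+o(\tau).
$$
Therefore either $v_0\in\D^*$, or $A[v(\tau)]\not\equiv0$ for all small $\tau>0$.

In the second case we truncate $v(\tau)$. Write $v(\tau)=\nabla^\perp\psi$, with $\psi$ vanishing at infinity. Integration from infinity gives $|D^j\psi|\leq C\jp x^{-2-j}$ for $j\leq N$. So the fields $\nabla^\perp(\chi(x/r)\psi)\in\D$, $r\geq1$, lie in a single $\D_{M'}$. As $r\to\infty$ they converge to $v(\tau)$, uniformly with all derivatives. By the continuity of $A$, they belong to $\D^*$ for large $r$. It remains to let $\tau\to0$. \fin

\noindent{\bf Proof of Theorem \ref{t1} (i).} Under (H) we have $R(t)=e^{\lambda t/3}$, so the upper bounds are given by \eqref{up2}. The group $e^{t(L-\lambda)}$, $t\in\R$, is bounded on the finite-dimensional space $\E$. By Lemma \ref{lW} there are $b,\e_0>0$, depending only on $U$ and $\Gamma$, with this property: if $b<\|\phi\|<2b$, then $W(e^{t(L-\lambda)}\phi)$ has norm at least $2\e_0$ in $L^\infty(\T)$ and in $L^2(\T)$, for all $t$.

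Let $v_0\in\D^*$. By homogeneity, there is a closed disc $B$ avoiding the origin on which $b<\|A\|<2b$. Uniformly for $\xi\in B$ and $x\in R(t)\xi+\cell$, we have
$$
e^{tL}A(x)=e^{t(L-\lambda)}A(\xi)+o(1).
$$
By Theorem \ref{t3}, for large $t$, the field $v(t)$ has norm at least $\e_0$ in $L^\infty$ and in $L^2$ on each of these cells. Among them, at least $cR(t)^2$ are disjoint. Hence $r_{\e_0}(t)\geq cR(t)$ and $\|v(t)\|_{L^2}\geq cR(t)$. \fin

\section{Flows that satisfy (H)}\label{s6}
We prove the two parts of Theorem \ref{t2} independently, using the perturbation theory of isolated eigenvalues \cite{K}. Let $\be=(1,0)$.

\subsection{The explicit example}
Set $\alpha=2/3$, and first take $\eta=0$ in \eqref{ex}. Then $L$ preserves each Fourier sector $e^{ij\alpha x_1}$. For $j=0$ its spectrum lies in $(-\infty,0]$. For $j\neq0$, the linearised vorticity solves
$$
\partial_t\omega=\Delta\omega-\partial_1\omega-\beta\sin x_2\,\partial_1(1+\Delta^{-1})\omega.
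$$
We use the classical energy-enstrophy form $q(\omega)=\sum_\xi(1-|\xi|^{-2})|\hat\omega(\xi)|^2$, for which
$$
\frac{d}{dt}q(\omega)=-2\sum_\xi(|\xi|^2-1)|\hat\omega(\xi)|^2.
$$
Thus $e^{2t}q(\omega(t))$ is nonincreasing. For $j=\pm1$, so is $e^{2\alpha^2t}q(\omega(t))$, because no value of $|\xi|^2$ lies in $(\alpha^2,1)$.

Consider, in the sector $j$, the spectral subspace of the eigenvalues with real part $>-1$. There $e^{2t}q(\omega(t))\to0$ as $t\to-\infty$, so $q\leq0$ on this subspace. Now $q$ is positive definite if $|j|\geq2$, and positive definite on a hyperplane if $|j|=1$. So the subspace is trivial for $|j|\geq2$, and has dimension at most one for $|j|=1$.

Since $0<\alpha<1$, the Kolmogorov flow $(\beta\sin x_2,0)$ has, for large $\beta$, an eigenvalue $\lambda_0$ with positive real part on this torus \cite{MS,Y}. The drift $-\partial_1$ only shifts the spectrum of the sector $j$ by $-ij\alpha$. So $\lambda_0$ belongs to the sectors $j=\pm1$. It is real, because it is unique in its sector and the operator without drift has a real matrix in the Fourier basis. Hence the unstable spectrum of $L$ consists of the two simple eigenvalues $\lambda_0\pm i\alpha$.

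We have $q(e^{i\alpha x_1})<0$, so the solution starting from $e^{i\alpha x_1}$ has norm at least $ce^{-\alpha^2t}$. As $\alpha^2<1$, it has a nonzero component on the unstable mode. In terms of velocities, $\Pi(0,\cos\alpha x_1)\neq0$.

For small $\eta$, the leading eigenvalues remain a simple conjugate pair, and $\Pi$ depends continuously on $\eta$. If $\eta\neq0$ we get
$$
L\Pi\be=\Pi L\be=-\Pi\,\partial_1U=-\alpha\eta\,\Pi(0,\cos\alpha x_1)\neq0,
$$
which proves (H).

\subsection{Genericity}
We perturb $U$ by a small patch of rapidly oscillating flow. At third order in its amplitude, the patch responds to a wind by a mean stress. This is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}.

Fields are now complex, $\langle w,\psi\rangle=\int_\T w\cdot\psi$ is bilinear, and $^t$ denotes the transpose. We write $\Res(z)=(z-L)^{-1}$ and $B_Hw=-\PP\dv(H\otimes w+w\otimes H)$. Take $\xi_1,\xi_2,\xi_3\in\R^2=\mathbb C$ equal to $e^{i\varphi}(1,\,2i,\,-1-2i)$ with $\varphi\in\R$, so that $\xi_1+\xi_2+\xi_3=0$. Let $\vartheta$ be real, smooth and supported in a small disc of $\T$. Set
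$$
\Psi(y)=\sum_{j=1}^3\sin(\xi_j\cdot y),\qquad H_n=n^{-1}\nabla^\perp\big(\vartheta(x)\Psi(nx)\big)\in\V,\qquad B_n=B_{H_n}.
$$
\begin{lm}\label{laka}
There is a constant $\zeta\neq0$ with the following property. Let $w$ and $\psi$ be smooth, periodic and divergence-free, and write $\psi={\rm const}+\nabla^\perp g$ with $g$ periodic. Then $n^2\langle B_n\Res(z)B_n\Res(z)B_nw,\psi\rangle$ converges, as $n\to\infty$, to
$$
\mathcal B(w,\psi)=\frac i4\int_\T\vartheta^3\Big(\bar\zeta e^{-i\varphi}(w_1-iw_2)(\partial_1+i\partial_2)^2g-\zeta e^{i\varphi}(w_1+iw_2)(\partial_1-i\partial_2)^2g\Big).
$$
The convergence is uniform for $z$ in compact subsets of the resolvent set, and for $w,\psi$ in bounded subsets of $C^\infty$.
\end{lm}
\proof The operators $\PP$ and $\Res(z)\PP$ are classical pseudodifferential operators, with the principal symbols of $\PP$ and $(-\Delta)^{-1}\PP$. On a wave packet $b(x)e^{in\xi\cdot x}$ with $\xi\neq0$, they act by a full expansion in powers of $1/n$, whose first term is given by the principal symbol. The non-oscillating part of $B_n\Res(z)B_nw$ is eventually paired with the oscillating field $H_n$, so it contributes $O(n^{-\infty})$.

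The limit is therefore $\int\vartheta^3\,\Sigma(w(x)):\nabla\psi\,dx$, where the linear map $\Sigma$ is computed with frozen coefficients. Namely, with $H=\nabla^\perp\Psi$ and a constant vector $c$, $\Sigma(c)$ is the mean of $H\otimes V_2+V_2\otimes H$, where
$$
V_1=\Delta^{-1}(c\cdot\nabla H),\qquad V_2=\Delta^{-1}\PP\dv(H\otimes V_1+V_1\otimes H).
$$
Let $c$ be real. Write $V_j=\nabla^\perp\Psi_j$, $d_j=|\xi_j|^2$, $b_j=c\cdot\xi_j/d_j$ and $J=\det(\xi_1,\xi_2)\neq0$. Then
$$
\Psi_1=-\sum_jb_j\cos(\xi_j\cdot y),\qquad\Delta^2\Psi_2=H\cdot\nabla\Delta\Psi_1+V_1\cdot\nabla\Delta\Psi.
$$
For a cyclic permutation $(h,j,l)$ of $(1,2,3)$, the coefficient of $\sin(\xi_l\cdot y)$ in $\Psi_2$ is thus $J(d_j-d_h)(b_h+b_j)/(2d_l^2)$. Hence
$$
\Sigma(c)=\frac J2\sum_{\rm cyc}\frac{(d_j-d_h)(b_h+b_j)}{d_l^2}\,\xi_l^\perp\otimes\xi_l^\perp.
$$
In complex notation, $(\xi_l^\perp\otimes\xi_l^\perp)^\circ=-\xi_l^2$ and $b_h+b_j=-{\rm Re}\big(c\,\xi_l^2/(\xi_1\xi_2\xi_3)\big)$. The coefficient of $\bar c$ in $\Sigma(c)^\circ$ is a multiple of $\sum_{\rm cyc}(d_j-d_h)=0$. We are left with
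$$
\Sigma(c)^\circ=\frac{Jc}{4\xi_1\xi_2\xi_3}\sum_{\rm cyc}(d_j-d_h)\frac{\xi_l^4}{|\xi_l|^4}=\zeta e^{i\varphi}c.
$$
For $\varphi=0$ the last sum equals $3\big((1+2i)^4/25-1\big)$, so $\zeta\neq0$.

Finally, let $S_\pm=S_{11}-S_{22}\pm2iS_{12}$. The symmetric part $S$ of $\nabla\psi$ is trace-free, so $\Sigma:S=(\Sigma_+S_-+\Sigma_-S_+)/4$. Moreover $S_\pm=\pm i(\partial_1\pm i\partial_2)^2g$. Extending $\Sigma$ linearly to complex vectors gives the formula. \fin

Let $O$ be a nonempty open subset of $\{\lambda>0\}$. We look for a nonempty open subset of $O$ where (H) holds. After shrinking $O$, there is $c>0$ such that no eigenvalue has real part $c$, and the total multiplicity of the eigenvalues in $\{{\rm Re}\,z>c\}$ is constant and positive.

The number of distinct such eigenvalues is bounded and lower semicontinuous in $U$. Shrinking $O$ around a maximiser, we may assume it constant, so that these eigenvalues do not split. For each of them, say $\mu$, let $p\geq1$ be the order of the pole of $\Res(z)$ at $\mu$, and $q\geq0$ that of $\Res(z)\be$. These integers are also bounded and lower semicontinuous, and we may assume them constant on $O$.

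It suffices to prove $p=q=1$ for each $\mu$. Since $q\leq p$, we suppose for contradiction that
\begin{equation}\label{contra}
q=0\quad\hbox{or}\quad p\geq2.
\end{equation}
Choose a trigonometric polynomial $U\in O$, and a small circle around $\mu$. For a smooth divergence-free $\psi$, set
$$
w^*=\lim_{z\to\mu}(z-\mu)^q\Res(z)\be,\qquad\psi^*=\lim_{z\to\mu}(z-\mu)^p\Res(z)^t\psi.
$$
We choose $\psi$ so that $\psi^*\neq0$; then $L^t\psi^*=\mu\psi^*$. If $q\geq1$, then $w^*$ is an eigenfunction of $L$. If $q=0$, then $(\mu-L)w^*=\be$. In both cases $w^*\neq0$. The stream functions of $w^*$ and $\psi^*$ solve fourth order elliptic equations with analytic data, so both fields are real-analytic.

Let $\mu(\e)=\mu+\sum_{j\geq1}\mu_j\e^j$ and $\Res_\e(z)$ be the eigenvalue and the resolvent for $U+\e H_n$. On the circle,
$$
\langle\Res_\e(z)\be,\psi\rangle=\sum_{j\geq0}\e^jr_j(z),\qquad r_j=\langle(\Res B_n)^j\Res\be,\psi\rangle.
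$$
Since $q$ is constant on $O$, we have for each $n$ and all small real $\e$
\begin{equation}\label{contour}
\oint(z-\mu)^{p-1}(z-\mu(\e))^q\,\langle\Res_\e(z)\be,\psi\rangle\,dz=0.
\end{equation}
The quantities $\mu_1$ and $r_1$ are integrals of $H_n$ against smooth functions independent of $n$, so they are $O(n^{-\infty})$. As $B_n\Res(z)$ has norm $O(n)$ on $L^2$, the quantities $\mu_2$ and $r_2$ are $O(n^2)$. The coefficient of $\e^3$ in \eqref{contour} therefore gives
$$
\oint(z-\mu)^{p+q-1}r_3\,dz-q\mu_3\oint(z-\mu)^{p+q-2}r_0\,dz=O(n^{-\infty}).
$$
The second term vanishes by \eqref{contra}, because $(z-\mu)^qr_0$ is holomorphic inside the circle. Multiply by $n^2$, apply Lemma \ref{laka} to $\Res(z)\be$ and $\Res(z)^t\psi$, and take the residue. We obtain $\mathcal B(w^*,\psi^*)=0$.

This holds for all $\varphi$ and $\vartheta$. Writing $\psi^*={\rm const}+\nabla^\perp g$, we deduce
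$$
(w^*_1-iw^*_2)(\partial_1+i\partial_2)^2g\equiv0,\qquad(w^*_1+iw^*_2)(\partial_1-i\partial_2)^2g\equiv0.
$$
Since $w^*\neq0$, analyticity forces one of the functions $(\partial_1\pm i\partial_2)^2g$ to vanish identically. By Fourier series $g$ is constant, and so is $\psi^*$. But $L^t$ annihilates the constants, while $L^t\psi^*=\mu\psi^*\neq0$. This contradiction completes the proof of Theorem \ref{t2}. \fin

\end{document}
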